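\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{Smoothing Symmetric Powers of del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

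\begin{abstract}
We prove that every symmetric power of a del Pezzo surface has unobstructed deformations and is smoothable. The smoothings are Fano manifolds with the same Picard number as the surface.

For the projective plane this gives, for each $n\geq2$, a twenty-dimensional family of Fano manifolds of dimension $2n$, Picard number one and index three, whose general member is K\"ahler--Einstein. The first of these families consists of the cubic fourfolds. We also smooth the symmetric powers of Enriques surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fano manifolds of large dimension and Picard number one are hard to construct, and most known examples are zero loci in homogeneous varieties or moduli spaces. Singular Fano varieties are plentiful, so one would like to know which of them can be smoothed. In this paper we settle that question for the symmetric powers $\Sym^nS=S^n/\Sigma_n$ of del Pezzo surfaces.

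The model is a classical example. The variety $\Sym^2\PP^2$ is the cubic hypersurface of singular conics in $\PP^5$, so it deforms to a smooth cubic fourfold. A first order deformation is given by a plane sextic. This degeneration plays an important part in the study of the period map for cubic fourfolds \cite{Ha,La}. For $n\geq3$, however, $\Sym^nS$ is not a local complete intersection. Its singularities become worse as $n$ grows, and there is no single equation to perturb.

Much more is known about the crepant resolution of $\Sym^nS$, the Hilbert scheme of points. Its deformations were studied by Fantechi \cite{Fa}, Hitchin \cite{Hi} and Li \cite{Li}. They come from deformations of $S$ and from sections of $\omega_S^{-1}$, and the local model is the Calogero--Moser space \cite{Wi}. For a surface with a symplectic form this describes the deformations of the symmetric power as well, up to a finite cover \cite{Na}. For $\PP^2$ it does not: the Hilbert scheme acquires two parameters, whereas cubic fourfolds have twenty.

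Three problems therefore remain for a del Pezzo surface $S$ and general $n$.
\begin{enumerate}
\item Decide whether $\Sym^nS$ is smoothable.
\item Determine its deformation space.
\item Describe the Fano manifolds, if any, to which it deforms.
\end{enumerate}
We solve the first two, and for the third we compute the basic invariants. The deformations turn out to be governed by sections of $\omega_S^{-2}$.

\subsection{Fano Manifolds from Symmetric Powers}
We work over $\C$. Del Pezzo surfaces are smooth, and $(2n-1)!!=1\cdot3\cdots(2n-1)$.

\begin{thm}[Theorems~\ref{main} and \ref{invariants}, Proposition~\ref{KE}]\label{intro1}
Let $S$ be a del Pezzo surface of degree $d$ and let $n\geq2$. Then $\Sym^nS$ has unobstructed deformations, and its general deformation is a smooth Fano variety $Y$ of dimension $2n$. Moreover:
\begin{enumerate}
\item $Y$ has Picard number $10-d$ and $(-K_Y)^{2n}=(2n-1)!!\,d^n$.
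\item $H^0(Y,T_Y)=0$ and $\dim H^1(Y,T_Y)=d+11$.
\item If $S$ has a K\"ahler--Einstein metric, then so does $Y$.
\end{enumerate}
\end{thm}

For the plane this is a statement about the Chow variety of curves of degree $n$ that are unions of lines.

\begin{corollary}[Corollary~\ref{plane}]\label{intro2}
The Chow variety $\Sym^n\PP^2\subset\PP^{n(n+3)/2}$ is a flat limit of smooth subvarieties. These are Fano manifolds of dimension $2n$, degree $(2n-1)!!$, Picard number one and index three, and they depend on twenty moduli.
\end{corollary}

\begin{remark}
(1) For $n=3$ these are the invariants of the Peskine sixfolds attached to trivectors in ten variables (see \cite{BFM}). A degeneration of such trivectors governed by plane sextics is studied in \cite{DHOV}. We expect, but do not prove, that our sixfolds are the Peskine sixfolds. For $n\geq4$ we know of no earlier smoothing of $\Sym^n\PP^2$. Fano manifolds of index three in dimensions divisible by four have been obtained from involutions of hyperk\"ahler manifolds in \cite{FMOS}.

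(2) For $n=2$ and $d=3,2,1$, the theorem gives Fano fourfolds of Picard number $7,8,9$ and degree $27,12,3$. They are not products, and they map birationally onto cubic fourfolds (Corollary~\ref{fourfolds}). This should be compared with Casagrande's work \cite{Ca}, which bounds the Picard number of a Fano fourfold that is not a product of surfaces by $9$, and in which blow-ups of cubic fourfolds appear as possible cases.
\end{remark}

\subsection{General Results}
The proof uses only a few vanishing properties of $S$.

\begin{thm}[Theorem~\ref{main}]\label{intro3}
Let $S$ be a smooth projective surface with
\begin{equation}\label{vanishing}
H^1(\cO_S)=H^2(\cO_S)=H^2(T_S)=H^1(\omega_S^{-2})=0.
\end{equation}
Suppose that $\omega_S^{-2}$ has a section whose zero scheme is a smooth curve or is empty. Then, for every $n\geq2$, the variety $\Sym^nS$ is smoothable and its deformation space is smooth of dimension $h^1(T_S)+h^0(\omega_S^{-2})$.
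\end{thm}

This applies to Enriques surfaces, although these have no nonzero Poisson structure. The resulting manifolds have Calabi--Yau double covers (Corollary~\ref{enriques}).

\subsection{Methods}
Outside a subset of codimension four, $\Sym^nS$ has only transversal $A_1$ singularities, and a section $\mu$ of $\omega_S^{-2}$ prescribes a first order deformation of them. A depth argument in the manner of Schlessinger \cite{Sc} shows that obstructions can be detected at the general points of the strata of codimension four. Reduction to strata of small codimension is also the basis of Namikawa's work on symplectic varieties \cite{Na}.

When the zero scheme of $\mu$ is smooth, we show that a deformation is determined locally by its first order term $\mu$. This is an instance of the principle that infinitesimal stability implies stability \cite{Ma}. At a general point of a stratum the deformation is therefore a product of Calogero--Moser families, and so it extends to all orders.

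Smoothness requires a second local model, at the points where $\mu$ vanishes. We construct it by the same obstruction argument. We then prove that its general fibre is smooth by induction on $n$, using one explicit identity between two vector fields and two functions.

\subsection{Further Directions}
The section $\mu$ defines a K3 double cover of $S$, and for cubic fourfolds the Hodge structure of this cover appears in the limit of $H^4$. It would be interesting to compute the Hodge structures of all our manifolds and to relate them to hyperk\"ahler manifolds. One would also like equations for the eightfolds of degree $105$ in $\PP^{14}$ given by Corollary~\ref{intro2}.

\section{Background Material}\label{background}

This section fixes notation and recalls the facts about deformations and symmetric powers that we need.

\subsection{Deformations}
Put $\Lambda_k=\C[s]/(s^{k+1})$ and $\Lambda_\infty=\C[[s]]$. For a variety $X$ with cotangent complex $L_X$, write
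$$\cT^i=\mathcal Ext^i(L_X,\cO_X),\qquad \TT^i=\operatorname{Ext}^i(L_X,\cO_X).$$
The sheaves $\cT^i$ are coherent, $\cT^0$ is the sheaf of derivations, and there is a spectral sequence $H^p(X,\cT^q)\Rightarrow\TT^{p+q}$. First order deformations are classified by $\TT^1$. A deformation over $\Lambda_k$ has an obstruction class in $\TT^2$, which vanishes precisely when the deformation extends over $\Lambda_{k+1}$.

The same statements hold for a complete local ring $R=\widehat\cO_{X,y}$, with the modules $T^i(R)=\cT^i_y\otimes R$ in place of $\TT^i$, and the classes are compatible with passage from $X$ to $R$. They also hold for graded deformations of graded rings, using the appropriate graded pieces. References are \cite{Il,St,Pi}.

Write $R=P/I$ with $P$ a power series ring. Then $T^1(R)$ is the cokernel of $\operatorname{Der}(P,R)\to\Hom_P(I,R)$. An element of $T^0(R)$ lifts to a derivation $v$ of $P$ preserving $I$, and it acts on $T^1(R)$ by
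\begin{equation}\label{action}
(v\cdot\phi)(f)=v(\phi(f))-\phi(v(f)),\qquad \phi\in\Hom_P(I,R),\ f\in I.
\end{equation}
This expression is $R$-linear in $v$. Its class is the obstruction to lifting $v$ to the first order deformation given by $\phi$.

Consider a flat family over $\Lambda_\infty$, or over a smooth pointed curve with local parameter $s$, and a point $y$ of its central fibre. We call the family a \emph{smoothing at $y$} if $y$ is not in the closure of the singular loci of the other fibres. Equivalently, some power of $s$ lies in the relative Jacobian ideal of the complete local ring at $y$. Thus the property depends only on this ring as a $\Lambda_\infty$-algebra. It is preserved by fibre products over the base.

\subsection{Symmetric Powers}
Let $S$ be a smooth connected quasi-projective surface, let $n\geq2$, and put $X=\Sym^nS$. The quotient map $q:S^n\to X$ is \'etale in codimension one and $X$ is Gorenstein. We have $\cT^0=(q_*T_{S^n})^{\Sigma_n}$, and so $\cT^0$ is a maximal Cohen--Macaulay sheaf. For a line bundle $L$ on $S$, the bundle $L\boxtimes\dots\boxtimes L$ descends to a line bundle $L^{(n)}$ on $X$, and $\omega_X=\omega_S^{(n)}$.

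Let $j:U\hookrightarrow X$ be the open set of cycles with at least $n-1$ distinct points. Its complement $W$ is empty or has pure codimension four. Put $Z=S\times\Sym^{n-2}S$, with projection $\mathrm{pr}:Z\to S$ and finite morphism
$$\nu:Z\to X,\qquad (p,\zeta)\mapsto 2p+\zeta.$$
Over $U$ the map $\nu$ is an isomorphism onto the singular locus. Set
$$\cN=\nu_*\mathrm{pr}^*\omega_S^{-2}.$$
This is a Cohen--Macaulay sheaf whose support has dimension $2n-2$.

\begin{lemma}\label{cohomology}
Suppose that $S$ is projective and $H^1(\cO_S)=H^2(\cO_S)=0$. Then $H^i(\cO_X)=0$ for $i>0$, and for all $i$
$$H^i(X,\cT^0)=H^i(S,T_S),\qquad H^i(X,\cN)=H^i(S,\omega_S^{-2}).$$
\end{lemma}

\begin{proof}
Apply the K\"unneth formula on $S^n$ and on $S\times S^{n-2}$, and take invariants.
\end{proof}

\section{Cotangent Sheaves and Local Uniqueness}

In this section we compute $\cT^1$ for $X=\Sym^nS$ and locate the obstructions. We then show that a sufficiently general first order deformation determines all higher order terms locally.

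\subsection{The Sheaves $\cT^1$ and $\cT^2$}
Let $2p+\zeta$ be a singular point of $U$ and let $x,u$ be coordinates on $S$ near $p$. Write $(x_1,u_1)$ and $(x_2,u_2)$ for the two points near $p$, and put
\begin{equation}\label{abc}
a=(x_1-x_2)^2,\qquad b=(x_1-x_2)(u_1-u_2),\qquad c=(u_1-u_2)^2.
\end{equation}
Locally $X$ is the product of the cone $ac=b^2$ with a smooth variety. Hence $\cT^i|_U=0$ for $i\geq2$, and $\cT^1|_U$ is a line bundle on the singular locus. We identify it with $\cN|_U$ by the rule
\begin{equation}\label{rule}
\big[\,ac-b^2=s\phi\,\big]\ \longmapsto\ \phi|_Z\,(\partial_x\wedge\partial_u)^2.
\end{equation}
A change of coordinates on $S$ acts on $(a,b,c)$, modulo $(a,b,c)^2$, by the symmetric square of its Jacobian matrix. It therefore multiplies the equation $ac-b^2$ by a unit whose restriction to $Z$ is the square of the Jacobian determinant. So \eqref{rule} is independent of the coordinates.

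\begin{prop}\label{cotangent}
\begin{enumerate}
\item The identification \eqref{rule} extends to an isomorphism $\cT^1\cong\cN$.
\item Let $V\subset X$ be an open set meeting every irreducible component of $W$. Then a global section of $\cT^2$ that vanishes on $V$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\mathcal K=R\mathcal Hom(L_X,\cO_X)$. The complex $L_X$ lies in degrees $\leq0$ and $\cO_X$ has depth at least four along $W$. Hence the local cohomology sheaves $\cH^i_W(\mathcal K)$ vanish for $i<4$. It follows that $\cT^i=\cH^i(Rj_*j^*\mathcal K)$ for $i\leq2$.

The sheaf $\cT^0$ also has depth at least four along $W$, so $R^ij_*j^*\cT^0=0$ for $i=1,2$. The only cohomology sheaves of $j^*\mathcal K$ are $j^*\cT^0$ in degree zero and $j^*\cN$ in degree one. Therefore
$$\cT^1=j_*j^*\cN\qquad\text{and}\qquad \cT^2\subseteq R^1j_*j^*\cN=\cH^2_W(\cN).$$
Since $\cN$ has depth at least two along $W$, we have $\cH^0_W(\cN)=\cH^1_W(\cN)=0$, and (1) follows.

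A section as in (2) is supported on $F=W\smallsetminus V$, which has codimension at least five in $X$. So $\cN$ has depth at least three along $F$, and $\cH^0_F(\cH^2_W(\cN))=\cH^2_F(\cN)=0$.
\end{proof}

\subsection{Deformations of Type $\mu$}

\begin{defn}
A section $\mu\in H^0(S,\omega_S^{-2})$ is \emph{transverse} if its zero scheme $\Gamma$ is a smooth curve or is empty. We also write $\mu$ for the section $\mathrm{pr}^*\mu$ of $\cT^1$.

Consider a deformation of $X$, or of one of its complete local rings, over $\Lambda_k$ with $1\leq k\leq\infty$ or over a smooth pointed curve with parameter $s$. We say that it has \emph{type $\mu$} if its first order class maps to $\mu$ in $\cT^1$. For $n=1$ we regard every deformation as having type $\mu$.
\end{defn}

\begin{lemma}\label{normal}
Let $\mu$ be transverse and $p\in S$. There are analytic coordinates centred at $p$ in which $\mu$ equals
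$$\mu_0=(\partial_x\wedge\partial_u)^2\quad\text{if }p\notin\Gamma,\qquad
\mu_1=u\,(\partial_x\wedge\partial_u)^2\quad\text{if }p\in\Gamma.$$
Every formal section of $\omega_S^{-2}$ at $p$ is the Lie derivative $L_w\mu$ along some formal vector field $w$.
\end{lemma}

\begin{proof}
Choose coordinates with $\mu=e\,u^\epsilon(\partial_x\wedge\partial_u)^2$, where $e$ is a unit and $\epsilon\in\{0,1\}$, and replace $x$ by $\int_0^x e^{-1/2}dx$. For $w=f\partial_x+g\partial_u$ we have
$$L_w\mu_0=-2(f_x+g_u)\,\mu_0,\qquad L_w\mu_1=\big(g-2u(f_x+g_u)\big)\,\mu_0.$$
The first coefficient can be made arbitrary by the choice of $f$. For the second, choose $g=g(x)$ to get the required value on $u=0$ and then choose $f$.
\end{proof}

\begin{lemma}\label{surjective}
Let $\mu$ be transverse, $y\in X$ and $R=\widehat\cO_{X,y}$. Then the map $T^0(R)\to T^1(R)$, $v\mapsto v\cdot\mu$, is surjective.
\end{lemma}

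\begin{proof}
By \eqref{action} the image is an $R$-submodule. A formal vector field $w$ on $S$ along the support of $y$ acts diagonally and gives some $v\in T^0(R)$. Since \eqref{rule} is natural, $v\cdot\mu=\mathrm{pr}^*L_w\mu$. By Lemma~\ref{normal} the image thus contains the pullback of every formal section of $\omega_S^{-2}$ along the support of $y$.

These pullbacks generate $\cN_y\otimes R$, because $(\mathrm{pr},\nu):Z\to S\times X$ is a closed embedding. To see this we may take $S$ affine. The functions on $\Sym^{n-2}S$ are then generated by the power sums $\sum_{z\in\zeta}f(z)$, and such a sum equals $\sum_{z\in 2p+\zeta}f(z)-2f(p)$.
\end{proof}

\begin{prop}\label{unique}
Let $\mu$ be transverse, $R=\widehat\cO_{X,y}$ and $1\leq \ell\leq\infty$. Any two deformations of $R$ over $\Lambda_\ell$ of type $\mu$ are isomorphic.
\end{prop}

\begin{proof}
Write $R=P/I$, and let the deformations be defined by ideals $J$ and $J'$ of $P\widehat\otimes\Lambda_\ell$. After an automorphism of this ring we may assume that $J\equiv J'$ modulo $s^2$. Let $\phi\in\Hom_P(I,R)$ be their common first order term. Thus an element of $J$ has the form $F=f+sf_1+\cdots$, with $f\in I$ and $f_1\equiv\phi(f)$ modulo $I$.

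Suppose that $J\equiv J'$ modulo $s^{k+1}$, where $1\leq k<\ell$. Modulo $s^{k+2}$ the two ideals differ by some $\tau\in\Hom_P(I,R)$. Let $v$ be a derivation of $P$ preserving $I$. Modulo $J+(s^{k+2})$ we have $s^{k+1}I\equiv0$ and $s^kv(f)\equiv-s^{k+1}\phi(v(f))$. Hence
$$\exp(s^kv)F\equiv s^kv(f)+s^{k+1}v(f_1)\equiv s^{k+1}(v\cdot\phi)(f).$$
So applying $\exp(s^kv)$ leaves $J$ unchanged modulo $s^{k+1}$ and changes $\tau$ by $\pm v\cdot\phi$.

By Lemma~\ref{surjective} we can choose $v$ so that the class of $\tau$ in $T^1(R)$ becomes zero. An automorphism congruent to the identity modulo $s^{k+1}$ then makes $\tau$ itself zero, and so $J\equiv J'$ modulo $s^{k+2}$. The automorphisms used at this step are the identity modulo $s^k$, so the process also converges when $\ell=\infty$.
\end{proof}

\section{The Two Local Models}

We now construct a deformation of $\Sym^m\C^2$ for each of the normal forms in Lemma~\ref{normal} and prove that its general fibre is smooth. Let
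$$A=\C[x_1,\dots,x_m,u_1,\dots,u_m]^{\Sigma_m},$$
bigraded by $\deg x_i=(1,0)$ and $\deg u_i=(0,1)$. For $m=1$ both models are the trivial family.

\subsection{The Calogero--Moser Model}
The first model is the Calogero--Moser family, with its parameter replaced by the square of that parameter. The following result is well known in other forms.

\begin{prop}\label{CM}
There is a deformation $\cC_m\to\Spec\C[s]$ of $\Sym^m\C^2$ of type $\mu_0$ whose fibres over $s\neq0$ are smooth.
\end{prop}

\begin{proof}
Assume $m\geq2$. Consider the scheme of tuples $(P,Q,\alpha,\beta,t)$, where $P,Q$ are $m\times m$ matrices, $\alpha$ is a column, $\beta$ is a row, $t$ is a scalar and
$$[P,Q]+\alpha\beta=t\cdot1.$$
Let $C$ be its ring of $\mathrm{GL}_m$-invariant functions. By Gan and Ginzburg \cite[\S\S1--2]{GG}, the subscheme $t=0$ is a reduced complete intersection of dimension $m^2+2m$, and restriction to diagonal $P,Q$ with $\alpha=\beta=0$ identifies its ring of invariants with $A$. Hence $C$ is flat over $\C[t]$ and $C/tC=A$. The fibres over $t\ne0$ are the Calogero--Moser spaces, which are smooth \cite[\S1]{Wi}.

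The map $(P,Q,\alpha,\beta,t)\mapsto(P^T,Q^T,-\beta^T,\alpha^T,-t)$ induces an involution of $C$ that is trivial modulo $t$. If $C^\pm$ are its eigenspaces, then $C^-=tC^+$. So $C=C^+\otimes_{\C[s]}\C[t]$ with $s=t^2$. Therefore $\cC_m=\Spec C^+$ is a deformation of $\Spec A$ whose nonzero fibres are smooth.

This deformation is bigraded, with $\deg s=(2,2)$. By Proposition~\ref{cotangent}, $H^0(\cT^1)=\C[Z]\,\mu_0$. Its piece of bidegree $(-2k,-2k)$ is $\C\mu_0$ for $k=1$ and is zero for $k>1$. So the first order class is a constant multiple of $\mu_0$. If the constant were zero, the family would be trivial, which is impossible because $\Spec A$ is singular. Now rescale $s$.
\end{proof}

This model is enough to remove all local obstructions.

\begin{corollary}\label{obstruction}
Let $\mu$ be a transverse section on a smooth quasi-projective surface $S$. For any deformation of $X=\Sym^nS$ over $\Lambda_k$ of type $\mu$, with $1\leq k<\infty$, the obstruction class maps to zero in $H^0(X,\cT^2)$.
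\end{corollary}

\begin{proof}
Let $y=\sum m_ip_i$ be a point of $V=\Sym^n(S\smallsetminus\Gamma)$, with the $p_i$ distinct. The coordinates of Lemma~\ref{normal} identify $\widehat\cO_{X,y}$ with the complete local ring of $\prod\Sym^{m_i}\C^2$ at the origin. The fibre product of the $\cC_{m_i}$ gives a deformation of this ring, and it has type $\mu$, as one sees on $U$. By Proposition~\ref{unique}, its truncation over $\Lambda_k$ is isomorphic to the given deformation of $\widehat\cO_{X,y}$. The latter therefore extends.

So the obstruction vanishes on $V$. Since $V$ meets every component of $W$, Proposition~\ref{cotangent}(2) applies.
\end{proof}

\subsection{The Model Along the Zero Curve}
The section $\mu_1$ has bidegree $(-2,-1)$. It defines a bigraded first order deformation of $A$ with $\deg s=(2,1)$. Since $\Spec A$ is affine, Corollary~\ref{obstruction} lets us extend this successively to bigraded deformations over all $\Lambda_k$. Each bigraded piece stabilizes as $k$ grows. The direct sum of the stable pieces is a finitely generated bigraded $\C[s]$-algebra $B$, flat over $\C[s]$, with $B/sB=A$. Set
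$$\cP_m=\Spec B.$$
This is a deformation of type $\mu_1$. To study its singularities we need a few explicit functions and vector fields on it.

\begin{lemma}\label{identity}
Let $m\geq2$. There are elements $P_1,P_2,P_3\in B$ and $\C[s]$-linear derivations $D_0,D_1,D_2$ of $B$ with the following properties.
\begin{enumerate}
\item $D_0$ is locally nilpotent and $D_0P_1=m$.
\item The elements $P_1$, $D_1P_1$ and $D_2P_1$ have bidegrees $(1,0)$, $(0,1)$ and $(1,1)$.
\item $2D_1P_3-D_2P_2=\frac14\binom m2 s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof subscripts on $A$ and $B$ refer to the degree in $x$. Since $s$ has degree two, $B_0=A_0=\C[u_1,\dots,u_m]^{\Sigma_m}$ and $B_1=A_1$. The $A_0$-module $A$ is a graded direct summand of the free module $\C[x,u]$, so it is free. Hence $B$ is free over $A_0[s]$.

Put $\delta=\prod_{i<j}(u_i-u_j)^2$. The ring $A[\delta^{-1}]$ is the symmetric algebra over $A_0[\delta^{-1}]$ of the projective module $A_1[\delta^{-1}]$. The equalities $B_0=A_0$ and $B_1=A_1$ therefore give an identification
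$$B[\delta^{-1}]=A[\delta^{-1}][s]=\C[x,u,s,\delta^{-1}]^{\Sigma_m}.$$
We next determine which elements of this ring lie in $B$.

Use the notation \eqref{abc} and put $\delta'=\delta/c$. Let $A'$ be the ring of invariants of the transposition $(12)$ in $\C[x,u,1/\delta']$. Then $A'_0$ is \'etale over $A_0$, and
$$A'=A\otimes_{A_0}A_0'=A_0'[x_1+x_2,x_3,\dots,x_m,b,a]/(ac-b^2).$$
All the generators other than $a$ have degree one and so lift uniquely to $B'=B\otimes_{A_0}A_0'$. If $\tilde a$ is a homogeneous lift of $a$, the relation lifts to $\tilde ac-b^2=s\phi$ with $\phi\in A_0'$. Since the deformation has type $\mu_1$, the rule \eqref{rule} gives $\phi\equiv(u_1+u_2)/2$ modulo $c$. After changing $\tilde a$ by an element of $sA_0'$ we may assume that equality holds. Put
$$r=\frac s4,\qquad g_{ij}=\frac{u_i+u_j}{(u_i-u_j)^2}.$$
Then $B'$ is the subring of $\C[x,u,s,\delta^{-1}]$ generated by $A_0'$, $A_1'$, $s$ and
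$$\tilde a=(x_1-x_2)^2+2rg_{12}.$$
The image of $\Spec A_0'$ contains the generic point of the irreducible divisor $\delta=0$ in $\Spec A_0$, so $A_0=A_0[\delta^{-1}]\cap A_0'$. As $B$ is free over $A_0$, we conclude that
\begin{equation}\label{test}
B=B[\delta^{-1}]\cap B'.
\end{equation}

Now define
$$P_1=\sum_i x_i,\qquad P_2=\sum_i x_i^2+r\sum_{i<j}g_{ij},\qquad
P_3=\sum_i x_i^3+\frac{3r}2\sum_{i<j}(x_i+x_j)g_{ij}.$$
With $z=x_1+x_2$ we have
$$x_1^2+x_2^2+rg_{12}=\tfrac12(z^2+\tilde a),\qquad
x_1^3+x_2^3+\tfrac32rzg_{12}=\tfrac14(z^3+3z\tilde a).$$
The remaining part of $P_2$, and that of $P_3$, is a polynomial in $x_3,\dots,x_m$ plus an element of $s(A_0'+A_1')$. So the $P_i$ lie in $B$ by \eqref{test}.

Next define
$$D_0=\sum_i\partial_{x_i},\qquad D_1=\sum_i u_i\partial_{x_i},\qquad
D_2=\sum_i\big(3u_ix_i\partial_{x_i}-2u_i^2\partial_{u_i}\big).$$
These derivations preserve $B[\delta^{-1}]$ and $A_0'+A_1'$. Direct calculation gives
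\begin{equation}\label{Dg}
D_2g_{ij}=3(u_i+u_j)g_{ij}-1,
\end{equation}
and hence
$$D_0\tilde a=0,\qquad D_1\tilde a=2b,\qquad D_2\tilde a=3(u_1+u_2)\tilde a+3zb-2r.$$
So they preserve $B'$, and by \eqref{test} they preserve $B$.

The derivation $D_0$ lowers the degree in $x$, and (1) follows. We have $D_1P_1=\sum u_i$ and $D_2P_1=3\sum u_ix_i$, which gives (2). Finally, using \eqref{Dg},
\begin{align*}
2D_1P_3&=6\sum_iu_ix_i^2+3r\sum_{i<j}(u_i+u_j)g_{ij},\\
D_2P_2&=6\sum_iu_ix_i^2+r\sum_{i<j}\big(3(u_i+u_j)g_{ij}-1\big).
\end{align*}
Subtraction gives (3).
\end{proof}

\begin{prop}\label{Psmooth}
For every $m$, the fibres of $\cP_m$ over $s\ne0$ are smooth.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. The torus $(\C^*)^2$ permutes the nonzero fibres transitively, so it is enough to consider the fibre $M$ over $s=1$.

We first show that $\dim\operatorname{Sing}M\leq1$. Let $E\subset\cP_m$ be the closure of the singular loci of the nonzero fibres. Let $y=\sum m_ip_i$ be a point of the central fibre that is not on the line $\{m\cdot(x,0):x\in\C\}$. Each $p_i$ either lies off the axis $u=0$ or has $m_i<m$. By Lemma~\ref{normal} and Proposition~\ref{unique}, the completion of $\cP_m$ at $y$ is isomorphic to a completion of a fibre product of families $\cC_{m_i}$ and of families $\cP_{m_i}$ with $m_i<m$. By Proposition~\ref{CM} and induction, $y\notin E$.

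Thus $E\cap\{s=0\}$ has dimension at most one. Every component of $E$ is stable under the torus and so contains the origin. Hence $\dim E\leq2$, and $\dim\operatorname{Sing}M\leq1$.

Suppose that $M$ is singular. By Lemma~\ref{identity}(1), the flow of $D_0$ identifies $M$ with $M_0\times\C$, where $M_0=\{P_1=0\}$ and $P_1$ is the coordinate on the second factor. So $\operatorname{Sing}M=F\times\C$ for a nonempty finite set $F\subset M_0$.

Let $\C^*$ act with weight $i-2j$ in bidegree $(i,j)$. It fixes $s$, so it acts on $M_0$ and fixes each point $o\in F$. By Lemma~\ref{identity}(2), the functions $D_1P_1$ and $D_2P_1$ have the nonzero weights $-2$ and $-1$. They therefore vanish at $o$.

In characteristic zero every derivation is tangent to the reduced singular locus \cite{Se}. Since $P_1$ is a coordinate on that locus near $o$, the vector fields $D_1$ and $D_2$ both vanish at $o$. Then $2D_1P_3-D_2P_2$ vanishes at $o$, contradicting Lemma~\ref{identity}(3).
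\end{proof}

\begin{remark}
A deformation involving symmetric functions of one set of variables and of the squares of another also occurs in Wang's double affine Hecke algebras for the spin symmetric group \cite{Wa}. We do not use those algebras.
\end{remark}

\section{Smoothings: Construction}

We can now pass from the local models to projective varieties. The next result contains Theorem~\ref{intro3} and the first assertion of Theorem~\ref{intro1}.

\begin{thm}\label{main}
Let $S$ be a smooth projective surface that satisfies \eqref{vanishing} and has a transverse section $\mu$ of $\omega_S^{-2}$. Let $X=\Sym^nS$ with $n\geq2$.
\begin{enumerate}
\item The base of the miniversal deformation of $X$ is smooth, and its tangent space lies in an exact sequence
$$0\to H^1(S,T_S)\to\TT^1\to H^0(S,\omega_S^{-2})\to0.$$
\item There is a projective deformation of $X$ of type $\mu$ over a smooth pointed curve.
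\item In any such deformation, the fibres $X_s$ are smooth for all small $s\ne0$.
\end{enumerate}
The hypotheses hold for all del Pezzo surfaces and all Enriques surfaces.
\end{thm}

\begin{proof}
(1) By Lemma~\ref{cohomology} and Proposition~\ref{cotangent}(1),
$$H^2(X,\cT^0)=H^1(X,\cT^1)=0.$$
The spectral sequence now gives the stated exact sequence, and it shows that $\TT^2\to H^0(X,\cT^2)$ is injective. By Corollary~\ref{obstruction}, a first order deformation whose image in $H^0(\omega_S^{-2})$ is transverse extends over $\Lambda_\infty$. Such deformations form a dense open subset of $\TT^1$.

Write the miniversal base as $\C[[t_1,\dots,t_e]]/\mathfrak a$ with $e=\dim\TT^1$. The lowest order term of an element of $\mathfrak a$ vanishes on the tangent vector of every formal arc in the base. It therefore vanishes on a dense subset of $\TT^1$. Hence $\mathfrak a=0$.

(2) Take a formal deformation of type $\mu$. Since $H^2(\cO_X)=0$, a very ample line bundle on $X$ without higher cohomology lifts to it, together with its sections. This gives a $\Lambda_\infty$-point of the Hilbert scheme of a projective space. By Artin approximation \cite{Ar}, there is a map from a smooth pointed curve to the Hilbert scheme that agrees with this point modulo $s^2$.

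(3) Let $y=\sum m_ip_i\in X$. By Lemma~\ref{normal} and Proposition~\ref{unique}, the completion of the family at $y$ is isomorphic to a completion of the fibre product of the $\cC_{m_i}$ for $p_i\notin\Gamma$ and the $\cP_{m_i}$ for $p_i\in\Gamma$. By Propositions~\ref{CM} and \ref{Psmooth}, the family is a smoothing at $y$. This holds for every $y$ and the family is proper, so (3) follows.

On a del Pezzo surface the vanishings \eqref{vanishing} are standard. The system $|-2K_S|$ has no base points, so Bertini's theorem gives a transverse section. On an Enriques surface $\omega_S^{-2}\cong\cO_S$, and \eqref{vanishing} is again standard.
\end{proof}

\begin{corollary}\label{enriques}
Let $S$ be an Enriques surface and $n\geq2$. Then $\Sym^nS$ has a smooth deformation space of dimension $11$. It deforms to a smooth projective variety $Y$ whose canonical bundle has order two. The canonical double cover $\widetilde Y$ has trivial canonical bundle, and $H^i(\cO_{\widetilde Y})=0$ for $0<i<2n$.
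\end{corollary}

\begin{proof}
We have $h^1(T_S)=10$ and $h^0(\omega_S^{-2})=1$. By Lemma~\ref{cohomology}, the trivialization of $\omega_X^2$ extends to nearby fibres $Y$, and $H^i(\cO_Y)=0$ for $i>0$. In particular $\omega_Y$ is nontrivial. The last assertion follows from $H^i(\cO_{\widetilde Y})=H^i(\cO_Y)\oplus H^i(\omega_Y)$ and Serre duality.
\end{proof}

\section{Smoothings: Properties}

In this section $S$ is a del Pezzo surface of degree $d$, so its Picard number is $10-d$. We fix a deformation of $X=\Sym^nS$ as in Theorem~\ref{main}(2) and complete the proofs of Theorem~\ref{intro1} and Corollary~\ref{intro2}.

\subsection{Numerical Invariants}

\begin{thm}\label{invariants}
For small $s\neq0$, the variety $Y=X_s$ is a Fano manifold, and:
\begin{enumerate}
\item $(-K_Y)^{2n}=(2n-1)!!\,d^n$;
\item $Y$ has Picard number $10-d$;
\item $H^0(Y,T_Y)=0$ and $\dim H^1(Y,T_Y)=d+11$.
\end{enumerate}
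\end{thm}

\begin{proof}
(1) The variety $X$ is Gorenstein and $\omega_X^{-1}$ is ample, so $Y$ is Fano. Its degree is that of $X$, which is
$$\frac1{n!}(-K_{S^n})^{2n}=\frac{(2n)!}{2^n\,n!}\,d^n.$$

(2) Since $Y$ is Fano, it suffices to prove that $b_2(Y)=b_2(S)$. Embed the family in a projective space and cut it by a general linear subspace of codimension $2n-3$. This gives a family of threefolds $V_s$. For small $s\ne0$ the threefold $V_s$ is smooth, and $b_2(V_s)=b_2(X_s)$ by the Lefschetz theorem. Applying the Lefschetz theorem to $q^{-1}(V_0)\subset S^n$ and taking invariants gives $b_2(V_0)=b_2(S)$.

The threefold $V_0$ misses $W$. It has transversal $A_1$ singularities along a smooth curve $C\subset Z$, which is connected by Bertini's theorem. The section $\mu|_C$ has only simple zeros, and it has at least one because $\Gamma\neq\emptyset$. By \eqref{rule} and the Morse lemma with parameters, the family is given near a point of $C$ by
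$$ac-b^2=s\,\phi(z,s),$$
where $z$ is a coordinate on $C$ and $\phi(z,0)$ is a unit multiple of $\mu|_C$.

Where $\mu\neq0$, the Milnor fibre is homotopy equivalent to a $2$-sphere. At a zero of $\mu$ we may take $\phi=z$, and the Milnor fibre is contractible. So the sheaves of nearby cycles satisfy $R^1\psi\mathbb Q=0$, and $R^2\psi\mathbb Q$ is the extension by zero of a local system of rank one on $C\smallsetminus\{\mu=0\}$. By the Picard--Lefschetz formula, its monodromy around a zero of $\mu$ is $-1$. Hence $H^0(V_0,R^2\psi\mathbb Q)=0$. The spectral sequence of nearby cycles now gives $H^2(V_0,\mathbb Q)\cong H^2(V_s,\mathbb Q)$.

(3) Suppose that the general fibre has a nonzero vector field. Multiplying by a suitable power of $s$, we get a relative vector field near the central fibre whose restriction $v$ to $X$ is nonzero. By Lemma~\ref{cohomology}, $v$ is induced by a vector field $w$ on $S$. Since $v$ lifts to first order, $L_w\mu=0$. Thus $w$ is tangent to $\Gamma$. This is a smooth connected curve of genus $d+1\geq2$, so $w$ vanishes on it. Then $w$ lies in
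$$H^0(T_S\otimes\omega_S^2)=H^0(\Omega_S^1\otimes\omega_S)=H^2(T_S)^*=0,$$
a contradiction. So $H^0(T_Y)=0$.

Embed the fibres in $\PP^N$ by a large multiple of the anticanonical class. The groups $H^1(\cO)$, $H^2(\cO)$ and $H^1(\cO(1))$ vanish on $X$ and on $Y$. So at either variety the Hilbert scheme is smooth over the deformation functor, and its tangent space has dimension $\dim\TT^1-\dim\TT^0+\dim\mathrm{PGL}_{N+1}$. By Theorem~\ref{main}(1) the Hilbert scheme is smooth at $[X]$, and so this dimension is the same at $[Y]$. Riemann--Roch on $S$ then gives
$$h^1(T_Y)=h^0(\omega_S^{-2})-\chi(T_S)=(3d+1)-(2d-10)=d+11.\qedhere$$
\end{proof}

Since $H^2(\cO_X)=0$, every line bundle on $X$ extends to the nearby fibres. This gives projective models.

\begin{corollary}\label{plane}
Let $S=\PP^2$. Then $\operatorname{Pic}Y=\mathbb ZH$ with $-K_Y=3H$, and $H$ embeds $Y$ in $\PP^{n(n+3)/2}$ with degree $(2n-1)!!$. As $s\to0$ the images tend to the Chow variety $\Sym^n\PP^2$.
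\end{corollary}

\begin{proof}
Put $H=\cO(1)^{(n)}$, so that $-K_X=3H$. This bundle has $\binom{n+2}2$ independent sections and no higher cohomology. Its sections define the map that multiplies $n$ linear forms, which is a closed embedding in characteristic zero \cite[Chapter~4, \S2]{GKZ}. These properties persist on the nearby fibres, and $H^{2n}=(2n-1)!!$ by Theorem~\ref{invariants}(1).

The group $\operatorname{Pic}Y$ is free of rank one. If $H$ were divisible by a prime $p$, then $p^{2n}$ would divide $(2n-1)!!$. But the exponent of $p$ in $(2n)!$ is less than $2n$.
\end{proof}

\begin{corollary}\label{fourfolds}
For each $\rho$ with $1\leq\rho\leq9$ there is a smooth Fano fourfold of Picard number $\rho$ and degree $3(10-\rho)^2$ that is not a product of surfaces and has a birational morphism onto a cubic fourfold.
\end{corollary}

\begin{proof}
Take $n=2$, and let $S$ be a blow-up of $\PP^2$ of degree $d=10-\rho$. A product of del Pezzo surfaces of degrees $d_1,d_2$ with the same invariants would satisfy $d_1+d_2=10+d$ and $2d_1d_2=d^2$. As $d_i\leq9$, the first equation gives $d_1d_2\geq9(d+1)$, which contradicts the second.

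Let $H$ be the pullback to $X$ of the hyperplane bundle of $\Sym^2\PP^2\subset\PP^5$. It is globally generated, has six independent sections and no higher cohomology, and $H^4=3$. So it defines a morphism from $Y$ onto a hypersurface that spans $\PP^5$. The degree of the hypersurface times the degree of the morphism is $3$, so these degrees are $3$ and $1$.
\end{proof}

\subsection{K\"ahler--Einstein Metrics}
Since the deformation space is smooth, the last part of Theorem~\ref{intro1} reduces to a question about a linear representation.

\begin{prop}\label{KE}
If $S$ has a K\"ahler--Einstein metric, then so does the general deformation of $X=\Sym^nS$.
\end{prop}

\begin{proof}
The product metric on $S^n$ descends to an orbifold K\"ahler--Einstein metric on $X$, so $X$ is K-polystable \cite{Be}. K-semistability is an open condition \cite{BLX}, the stack of K-semistable Fano varieties has a good moduli space, and $G=\Aut X$ is reductive \cite{ABHX}. By Theorem~\ref{main}(1) and the \'etale slice theorem \cite{AHR}, this stack is \'etale locally isomorphic near $[X]$ to $[\TT^1/G]$, compatibly with good moduli spaces. Under this description the K-polystable varieties correspond to the closed orbits. A smooth K-polystable Fano variety is K\"ahler--Einstein \cite{CDS,Ti}. It is therefore enough to show that the general orbit in $\TT^1$ is closed.

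By Lemma~\ref{cohomology}, the identity component of $G$ is that of $\Aut S$. For a K\"ahler--Einstein del Pezzo surface this group is trivial, or is semisimple ($S=\PP^2$ or $\PP^1\times\PP^1$), or is a torus of rank two ($d=6$). In the last two cases $\TT^1=H^0(\omega_S^{-2})$.

In the semisimple case the general stabilizer is finite, by the proof of Theorem~\ref{invariants}(3), and so the general orbit is closed by Popov's criterion \cite{Po}. In the toric case the weights are the lattice points of a hexagon with the origin in its interior. A vector with all weight components nonzero therefore has a closed orbit.
\end{proof}

\end{document}
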